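\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cD}{\mathcal{D}}

\title{Advantage over a Random Assignment, Max-3SAT, and Quadratic Truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study by how much an efficient algorithm can beat a random assignment on a constraint satisfaction problem of bounded arity. H\aa stad and Venkatesh showed that the best advantage on $m$ constraints can be approximated within $O(\sqrt m)$, and proved a subpolynomial hardness factor. We show that the exponent $1/2$ is optimal for Max-3SAT unless $\mathrm{P}=\mathrm{NP}$, and we determine all Boolean predicates for which this is so. In terms of the number $n$ of variables, the threshold for Max-3SAT is $n^{1+o(1)}$. Given a nearly satisfiable formula, one can efficiently satisfy a fraction $7/8+\widetilde\Omega(1/n)$ of the clauses, while $7/8+n^{-1+\epsilon}$ is NP-hard. Both directions rest on a semidefinite certificate for a degree 2 part of the objective.
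\end{abstract}

\section{Introduction}

A uniformly random assignment is the basic benchmark in constraint satisfaction. It satisfies $7/8$ of the clauses of a 3SAT formula on average, and it is NP-hard to beat this by a constant even on satisfiable formulas \cite{Has01}. The next question is the size of the lower order term that can still be gained. Hardness is known for gains of $(\log\log n)^{-\Omega(1)}$ under almost linear reductions \cite{MR10}, and for gains of $2^{-\Omega(\sqrt{\log n})}$ on nearly satisfiable instances under quasi-polynomial reductions \cite{KP06}.

H\aa stad and Venkatesh \cite{HV04} proposed to measure an algorithm by its \emph{advantage} over the random assignment, relative to the best possible advantage. For $m$ linear equations modulo 2 with at most $k$ variables each, they obtained the ratio $O(\sqrt m)$. The same bound follows for all Boolean constraints of bounded arity. For $k\geq3$ they ruled out the ratio $2^{(\log m)^{1-\epsilon}}$, assuming that NP has no quasi-polynomial algorithms. Their polynomial hardness factors require equations of unbounded length. To our knowledge, the gap for bounded arity has remained open.

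Let us first recall the case of pairwise constraints. There the advantage of $z\in\{\pm1\}^n$ can be written as $z^TBz$, where $B$ has zero diagonal. Rounding the semidefinite programming (SDP) relaxation gives the ratio $O(\log n)$ \cite{CW04}.

For larger arity, progress has mostly concerned odd objectives, where a negative value can be turned into a positive one by flipping all variables. For equations with exactly three variables, Khot and Naor \cite{KN08} achieved the ratio $O(\sqrt{n/\log n})$. Barak et al.\ \cite{BMO15} treated equations of odd length in which each variable occurs boundedly often. Hsieh, Kothari, Pesenti and Trevisan \cite{HKPT24} gave Sum-of-Squares roundings for cubic forms, and reached $7/8+\widetilde\Omega(n^{-3/4})$ on satisfiable 3SAT formulas. For general formulas, the best ratio we know of is $O(\min\{\sqrt m,n^{3/2}\})$, from \cite{HV04}.

Our approach has a parallel in the work of Kim, Bandeira and Goemans \cite{KBG17} on community detection in hypergraphs. They truncate a polynomial on the hypercube to degree 2, and analyze the truncation through a dual SDP certificate: a diagonal matrix minus the quadratic form is positive semidefinite. (A related passage to a multigraph is used for hypergraph cuts in \cite{RT25}.) We apply similar certificates to worst-case instances. In our algorithms they bound the cost of exploiting the cubic terms. In our reduction they show that the cubic terms cannot be exploited.

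We concentrate on Max-3SAT, and turn to general predicates in Section \ref{sec:general}.

\subsection{Max-3SAT and its polynomial}

A \emph{formula} is a list of $m$ clauses, possibly with repetitions, each on three distinct variables among $x_1,\dots,x_n\in\{\pm1\}$. We write $\val$ for the largest fraction of clauses that can be satisfied. If $+1$ stands for true, the indicator of a clause with literals $z_1,z_2,z_3$ is
\begin{equation}
\label{eqn:clause}
\frac78+\frac18\Big(z_1+z_2+z_3-z_1z_2-z_1z_3-z_2z_3+z_1z_2z_3\Big).
\end{equation}
So $x$ satisfies a fraction $7/8+f(x)$ of the clauses, where the advantage
\begin{equation}
\label{eqn:f}
f(x)=a^Tx+x^TQx+\bA(x,x,x)
\end{equation}
is multilinear and has no constant term. The matrix $Q$ and the 3-tensor $\bA$ are symmetric and vanish on repeated indices. An algorithm has \emph{ratio} $\alpha$ if it finds $x\in\{\pm1\}^n$ with $f(x)\geq\max f/\alpha$.

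We write $\|f\|_1$ and $\|f\|_2$ for the $\ell_1$ and $\ell_2$ norms of the coefficients of $f$. Note that $|f|\leq\|f\|_1$ on $[-1,1]^n$. The symbol $\lesssim$ hides a constant that may depend on the predicate.

\section{Nearly satisfiable formulas}

Our first result makes the error term in the soundness of H\aa stad's theorem polynomially small.

\begin{theorem}
\label{thm:A}
Let $\eta,\epsilon>0$ be small constants. Given a formula with $n$ variables and $m$ clauses, it is NP-hard to distinguish $\val\geq1-\eta$ from
$$
\val\leq\frac78+\min\{n^{-1+\epsilon},\,m^{-1/2+\epsilon}\}.
$$
The same holds for linear equations modulo 2 with at most three variables each, with $1/2$ in place of $7/8$.
\end{theorem}

As $\epsilon$ is arbitrary, it is NP-hard to approximate the advantage within $m^{1/2-\epsilon}$ or within $n^{1-\epsilon}$. The first bound matches the algorithm of \cite{HV04}.

We outline the argument, which is carried out in Appendix \ref{app:A}. Start from $M$ equations $u_iu_jy_l=\sigma$ in two groups of variables $u$ and $y$. Replace each $u_i$ by the sum $s_i$ of a block of $b$ new variables, and for a large constant $K$ let
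\begin{equation}
\label{eqn:g}
g=\sum_{(i,j,l,\sigma)}\left(K\sigma s_is_jy_l-\frac{s_i^2-b}{2}-\frac{s_j^2-b}{2}\right).
\end{equation}
On the hypercube this is a cubic polynomial without constant term. A good solution of the original equations gives $g\approx KMb^2$.

For fixed $y$, however, $g$ is quadratic. It equals $Mb-s^T(D-A_y)s$, where $D$ is diagonal and $A_y$ is the signed adjacency matrix of a multigraph. If $D-A_y\succeq0$ for every $y$, then $g\leq Mb$ everywhere. We show that a variant of H\aa stad's reduction guarantees this in the negative case. The gap is then of order $b$, and $b$ can be an arbitrarily large power of $M$.

Deciding whether every matrix in a cube of matrices is positive semidefinite has long been known to be NP-hard \cite{Nem93}. Here we need a version with a large gap.

\section{Efficient approximation}

Following \cite{KBG17}, let $f_{(2)}(x)=a^Tx+x^TQx$ be the degree 2 truncation of (\ref{eqn:f}). The dual of its SDP relaxation is
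\begin{equation}
\label{eqn:dual}
\begin{aligned}
\min\quad&\tau=\lambda+\tr(\Lambda)\\
\text{subject to}\quad&\begin{pmatrix}\lambda&-a^T/2\\-a/2&\Lambda-Q\end{pmatrix}\succeq0,\qquad\Lambda\text{ is diagonal}.
\end{aligned}
\end{equation}
If $\tau$ is large, rounding the relaxation already gives a good assignment. If $\tau$ is small, then $L=\Lambda-Q$ is positive semidefinite with trace at most $\tau$. It follows that every random vector $w$ satisfies
\begin{equation}
\label{eqn:cost}
\EE\,w^TQw\geq-\ip{L,\EE\,ww^T}\geq-\tau\,\|\EE\,ww^T\|.
\end{equation}
So we may correlate $w$ with the cubic terms at little cost, provided that its covariance has small operator norm.

\begin{theorem}
\label{thm:B}
There is a randomized polynomial time algorithm which, given any polynomial $f$ of the form (\ref{eqn:f}), finds with high probability $x\in\{\pm1\}^n$ with
$$
f(x)\gtrsim\frac{\|f\|_1}{n\log^3n}.
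$$
In particular, the advantage in Max-3SAT, and in every Boolean constraint satisfaction problem of arity 3, can be approximated within $O(n\log^3n)$.
\end{theorem}

Theorems \ref{thm:A} and \ref{thm:B} show that the best ratio for Max-3SAT is $n^{1+o(1)}$.

To prove Theorem \ref{thm:B}, we look for a bounded random vector whose third moments follow $\bT=\sign(\bA)/n$. A first attempt is $g+g'+\bT(g,g',\cdot)$ with independent Gaussian vectors $g,g'$. Its covariance involves the Gram matrix of the slices of $\bT$, which can have an eigenvalue $\gamma$ as large as $n$. But this matrix has diagonal at most 1, so its large eigenspaces are spread over many coordinates. Inside them we can amplify both $g$ and $g'$ by $\sqrt\gamma$ and keep all variances bounded. The gain is then multiplied by $\gamma$, just like the cost in (\ref{eqn:cost}). Appendix \ref{app:B} has the details.

On satisfiable formulas the certificate gives more, because every satisfying assignment has $x^TLx\leq6\tau$. Adding this constraint to the approach of \cite{KN08} improves the exponent $3/4$ of \cite{HKPT24}.

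\begin{theorem}
\label{thm:C}
There is a randomized polynomial time algorithm which, given a satisfiable formula, satisfies with high probability a fraction $\frac78+\Omega\big(\frac{1}{\sqrt n\log n}\big)$ of the clauses.
\end{theorem}

\subsection{Almost 3-wise uniform distributions}

Suppose that a distribution on $\{\pm1\}^n$ has $|\EE\prod_{i\in S}x_i|\leq\epsilon$ whenever $1\leq|S|\leq k$. O'Donnell and Zhao \cite{OZ18} showed that it is within $O(\epsilon n^{k/2})$ of a $k$-wise uniform distribution in total variation. They proved this optimal for even $k$, leaving odd $k\geq3$ undecided. Theorem \ref{thm:B} determines the exponent for $k=3$.

\begin{corollary}
For $k=3$ the distance is $O(\epsilon n\log^3n)$.
\end{corollary}

\begin{proof}
The moment vectors $(\EE\prod_{i\in S}x_i)_{1\leq|S|\leq3}$ form a polytope with support function $f\mapsto\max f$. By Theorem \ref{thm:B}, it contains the $\ell_\infty$ ball of some radius $r\gtrsim1/(n\log^3n)$. Given the distribution $\nu$, choose $\nu'$ whose moments are $-r/\epsilon$ times those of $\nu$. Then $(r\nu+\epsilon\nu')/(r+\epsilon)$ is 3-wise uniform and within $\epsilon/r$ of $\nu$.
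\end{proof}

The factor $n$ is needed. Let $Z=\sum_ix_i/\sqrt n$. The distribution with density $Z^2$ has $\epsilon=2/n$. For a large constant $C$ and large $n$ it gives $\min\{Z^2,C\}$ a mean of at least 2, while a pairwise uniform distribution gives at most 1. So its distance is at least $1/C$.

\section{General predicates}
\label{sec:general}

Let $P:\{\pm1\}^k\to\{0,1\}$ be a nonconstant predicate with mean $\mu$. An instance of Max-CSP$(P)$ is a list of $m$ constraints, each applying $P$ to literals of $k$ distinct variables. The advantage $f(x)$ is the satisfied fraction minus $\mu$. Let
$$
\cD(P)=\{|S|:S\neq\emptyset,\ \widehat P(S)\neq0\},\qquad d=\max\cD(P).
$$
The algorithm of \cite{HV04} finds $x$ with $f(x)\gtrsim\|f\|_2$. Since $f$ has $O(\min\{m,n^d\})$ monomials, its ratio is $O(\min\{\sqrt m,n^{d/2}\})$. We can say exactly when the exponent of $m$ is optimal.

\begin{theorem}
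\label{thm:D}
\leavevmode
\begin{itemize}
\item[(i)] Suppose that $d\geq3$ and that $\cD(P)$ has an even element, and let $e$ be the largest one. There is $c>0$ such that, for every small $\epsilon>0$, it is NP-hard to distinguish $\val\geq\mu+c$ from $\val\leq\mu+\min\{n^{-e/2+\epsilon},m^{-1/2+\epsilon}\}$.
\item[(ii)] For every other predicate, the advantage can be approximated within $O(m^{1/2-1/(2d)})$ in randomized polynomial time.
\end{itemize}
\end{theorem}

For $e\geq4$, part (i) substitutes block sums into a form whose nonnegativity is hard to decide. This kind of hardness goes back to \cite{MK87}, and is known to exclude multiplicative approximation of biquadratic forms on spheres \cite{LNQY09}. Part (ii) uses known tools: it is an algorithmic form of the Bohnenblust--Hille inequality \cite{BH31}, obtained by the method of \cite{BMO15}. Both parts are proved in Appendix \ref{app:D}.

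\subsection{Comparison with odd predicates}

We collect the approximation thresholds for the advantage, assuming $\mathrm{NP}\not\subseteq\mathrm{BPP}$.
\begin{itemize}
\item For Max-$k$SAT, and for equations with at most $k$ variables, the threshold is $m^{1/2+o(1)}$ for every $k\geq3$. In terms of $n$, it is $n^{1+o(1)}$ for $k=3$ and $n^{k/2+o(1)}$ for even $k\geq4$.
\item For equations with exactly $k$ variables and even $k\geq4$, the thresholds are again $m^{1/2+o(1)}$ and $n^{k/2+o(1)}$. So the factor of $n$ that \cite{KN08} saves for $k=3$ cannot be saved for even $k\geq 4$.
\end{itemize}

In the planted model of \cite{KBG17}, pairwise information is what makes efficient recovery possible. In the worst case it has the opposite effect. Adding a small fraction of two-variable equations to a system of three-variable equations raises the threshold from at most $\sqrt n$ to $n^{1+o(1)}$.

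We do not determine the threshold for odd predicates, including equations with exactly three variables. For Max-$k$SAT with odd $k\geq5$, the exponent of $n$ is only located between $(k-1)/2$ and $k/2$. We also do not know whether Theorem \ref{thm:C} is optimal.

\begin{thebibliography}{HKPT24}
\small
\bibitem[ALM$^+$98]{ALMSS98} S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 45, 1998.
\bibitem[BH31]{BH31} H. F. Bohnenblust and E. Hille. On the absolute convergence of Dirichlet series. \emph{Ann. of Math.}, 32, 1931.
\bibitem[BMO$^+$15]{BMO15} B. Barak, A. Moitra, R. O'Donnell, P. Raghavendra, O. Regev, D. Steurer, L. Trevisan, A. Vijayaraghavan, D. Witmer, and J. Wright. Beating the random assignment on constraint satisfaction problems of bounded degree. In \emph{APPROX/RANDOM}, 2015.
\bibitem[CW04]{CW04} M. Charikar and A. Wirth. Maximizing quadratic programs: extending Grothendieck's inequality. In \emph{FOCS}, 2004.
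\bibitem[H\aa s01]{Has01} J. H\aa stad. Some optimal inapproximability results. \emph{J. ACM}, 48, 2001.
\bibitem[HKPT24]{HKPT24} J.-T. Hsieh, P. K. Kothari, L. Pesenti, and L. Trevisan. New SDP roundings and certifiable approximation for cubic optimization. In \emph{SODA}, 2024.
\bibitem[HV04]{HV04} J. H\aa stad and S. Venkatesh. On the advantage over a random assignment. \emph{Random Structures Algorithms}, 25, 2004.
\bibitem[KBG17]{KBG17} C. Kim, A. S. Bandeira, and M. X. Goemans. Community detection in hypergraphs, spiked tensor models, and Sum-of-Squares. In \emph{SampTA}, 2017.
\bibitem[KN08]{KN08} S. Khot and A. Naor. Linear equations modulo 2 and the $L_1$ diameter of convex bodies. \emph{SIAM J. Comput.}, 38, 2008.
\bibitem[KP06]{KP06} S. Khot and A. K. Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. In \emph{ICALP}, 2006.
\bibitem[LNQY09]{LNQY09} C. Ling, J. Nie, L. Qi, and Y. Ye. Biquadratic optimization over unit spheres and semidefinite programming relaxations. \emph{SIAM J. Optim.}, 20, 2009.
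\bibitem[MK87]{MK87} K. G. Murty and S. N. Kabadi. Some NP-complete problems in quadratic and nonlinear programming. \emph{Math. Programming}, 39, 1987.
\bibitem[Mos14]{Mos14} D. Moshkovitz. Parallel repetition from fortification. In \emph{FOCS}, 2014.
\bibitem[MR10]{MR10} D. Moshkovitz and R. Raz. Two-query PCP with subconstant error. \emph{J. ACM}, 57, 2010.
\bibitem[Nem93]{Nem93} A. Nemirovskii. Several NP-hard problems arising in robust stability analysis. \emph{Math. Control Signals Systems}, 6, 1993.
\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[OZ18]{OZ18} R. O'Donnell and Y. Zhao. On closeness to $k$-wise uniformity. In \emph{APPROX/RANDOM}, 2018.
\bibitem[Raz98]{Raz98} R. Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27, 1998.
\bibitem[RT25]{RT25} E. R\"aty and I. Tomon. Large cuts in hypergraphs via energy. \emph{Math. Proc. Cambridge Philos. Soc.}, 2025.
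\end{thebibliography}

\appendix

\section{Proof of Theorem \ref{thm:A}}
\label{app:A}

An instance of \emph{label cover} is a bipartite graph with a map $\pi_{vw}:R\to R'$ on each edge $(v,w)$. A labeling gives each left vertex an element of $R$ and each right vertex an element of $R'$. It satisfies $(v,w)$ if $\pi_{vw}$ sends the label of $v$ to the label of $w$.

\begin{theorem}[\cite{ALMSS98,Raz98}]
\label{thm:LC}
For every $\delta>0$ there are finite sets $R,R'$ for which it is NP-hard to distinguish instances in which some labeling satisfies all edges from instances in which no labeling satisfies more than a fraction $\delta$ of them.
\end{theorem}

We first derive a form of H\aa stad's theorem in which two of the three variables may take arbitrary real values.

\begin{lemma}
\label{lem:spectral}
Let $K\geq4$ be an integer. Given a list of equations $u_iu_jy_l=\sigma$ with $i\neq j$ and $\sigma\in\{\pm1\}$, it is NP-hard to distinguish the following cases, where $\EE$ averages over the list.
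\begin{itemize}
\item[(Yes)] Some $\pm1$ assignment satisfies at least a fraction $1-1/K$ of the equations.
\item[(No)] For every real vector $u$ and every $\pm1$ vector $y$,
$$
\EE\,\sigma u_iu_jy_l\leq\frac1K(\EE\,u_i^2)^{1/2}(\EE\,u_j^2)^{1/2}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
We use the long code test of \cite{Has01}, after grouping the left vertices into tuples as in the fortification of \cite{Mos14}. Apply Theorem \ref{thm:LC} with $\delta=1/(36K^5)$, and let $D=9K^2$.

Each right vertex $w$ has a table $F_w$ on $\{\pm1\}^{R'}$. It is forced to be odd by using one variable for each antipodal pair of entries. Each $D$-tuple $\bv$ of left vertices has two tables $G_\bv$ and $H_\bv$ on $\{\pm1\}^{R^D}$. The variables of the tables $F$ and $G$ form $u$, and those of the tables $H$ form $y$.

To generate an equation, choose independent uniform edges $(v_1,w_1),\dots,(v_D,w_D)$ and a uniform $t\in[D]$. Put $\bv=(v_1,\dots,v_D)$, $w=w_t$ and $\pi(r_1,\dots,r_D)=\pi_{v_tw}(r_t)$. Choose uniform $p\in\{\pm1\}^{R'}$ and $q\in\{\pm1\}^{R^D}$. Let $\nu\in\{\pm1\}^{R^D}$ have independent entries, each equal to $-1$ with probability $1/K$. The equation is
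$$
F_w(p)\,G_\bv(q)\,H_\bv\big(q\cdot(p\circ\pi)\cdot\nu\big)=1.
$$
Listing all outcomes with their multiplicities takes polynomial time.

If a labeling satisfies all edges, let each table return the coordinate indexed by its label or tuple of labels. The left side is then one coordinate of $\nu$, so we are in case (Yes).

Suppose now that no labeling satisfies more than a fraction $\delta$ of the edges. Let $F,G$ be real and let $H$ be $\pm1$-valued. By homogeneity we may assume $\EE\|F_w\|^2=\EE\|G_\bv\|^2=1$, where $\|\cdot\|$ is the $L^2$ norm under the uniform measure. Let $\rho=1-2/K$. For $\beta\subseteq R^D$, let $\pi_2(\beta)$ be the set of elements of $R'$ with an odd number of preimages in $\beta$. By Fourier expansion, the mean of the left side is
$$
\EE\sum_\beta\widehat F_w(\pi_2(\beta))\,\widehat G_\bv(\beta)\,\widehat H_\bv(\beta)\,\rho^{|\beta|}.
$$
By Cauchy--Schwarz over $(\bv,\beta)$, this is at most the seminorm $J(F)$ given by
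$$
J(F)^2=\EE_\bv\sum_\beta\widehat H_\bv(\beta)^2\rho^{2|\beta|}\Big(\EE\big[\widehat F_w(\pi_2(\beta))\,\big|\,\bv\big]\Big)^2.
$$
Write $F=F'+F''$, where $F'$ keeps the tables with $\|F_w\|>3K$ and $F''$ keeps the others. It suffices to show that $J(F')$ and $J(F'')$ are at most $1/(2K)$.

\smallskip\noindent\emph{Large tables.} Let $\phi(v)$ be the average of $\|F'_w\|$ over the edges $(v,w)$ at $v$. Then $\EE\,\phi(v_1)^2\leq1$ and $\EE\,\phi(v_1)\leq1/(3K)$. Since $\sum_\beta\widehat H_\bv(\beta)^2=1$ and the $v_t$ are independent,
$$
J(F')^2\leq\EE\Big(\frac1D\sum_{t=1}^D\phi(v_t)\Big)^2\leq\frac1D+\frac1{9K^2}\leq\frac1{4K^2}.
$$

\noindent\emph{Small tables.} Let $w$ choose a set $\alpha$ with probability $\widehat{F''_w}(\alpha)^2/(9K^2)$. These probabilities sum to at most 1, and the empty set has probability 0 because $F_w$ is odd. Let $\bv$ choose a set $\beta$ with probability $\widehat H_\bv(\beta)^2$. Each takes a uniform element of its set as a label, or an arbitrary label if it has no nonempty set. When $\alpha=\pi_2(\beta)$, the labels agree under $\pi$ with probability at least $1/|\beta|$.

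This yields a random labeling of the original instance with the same probability of agreement. Indeed, a left vertex $v$ can sample $t$ and the other $D-1$ entries of $\bv$, put itself in position $t$, and use the $t$-th component of the label of $\bv$. Hence the probability of agreement is at most $\delta$. By Jensen's inequality and $\rho^{2j}\leq e^{-4j/K}\leq K/j$,
$$
J(F'')^2\leq K\,\EE\sum_{\beta\neq\emptyset}\frac{\widehat H_\bv(\beta)^2\,\widehat{F''_w}(\pi_2(\beta))^2}{|\beta|}\leq9K^3\delta=\frac1{4K^2}.
$$
So we are in case (No).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take a list of $M$ equations from Lemma \ref{lem:spectral}. Replace each $u_i$ by a block $B_i$ of $b$ variables $x_p$, with sum $s_i$. For each equation $u_iu_jy_l=\sigma$ of the list, write down
\begin{itemize}
\item $K$ copies of $x_px_qy_l=\sigma$ for every $p\in B_i$ and $q\in B_j$, and
\item one copy of $x_px_q=-1$ for every unordered pair $\{p,q\}$ inside $B_i$ or inside $B_j$.
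\end{itemize}
The number $M'$ of new equations lies between $KMb^2$ and $(K+1)Mb^2$. The sum of $x_px_q$ over the pairs inside $B_i$ is $(s_i^2-b)/2$. So the number of satisfied equations minus the number of violated ones is the polynomial $g$ in (\ref{eqn:g}).

In case (Yes), give every variable of $B_i$ the value $u_i$. Then $g\geq(K-3)Mb^2$, so $g/M'\geq1-4/(K+1)$. In case (No), apply the lemma with $u=s$ to get
$$
K\,\EE\,\sigma s_is_jy_l\leq\tfrac12\EE\,s_i^2+\tfrac12\EE\,s_j^2.
$$
Hence $g\leq Mb$ and $g/M'\leq1/b$ for every assignment.

The satisfied fraction of the equations is $1/2+g/(2M')$. To obtain a formula, replace each equation by the four clauses that forbid its violating assignments, using one extra dummy variable for the equations of length two. All four clauses hold if the equation does, and exactly three hold otherwise. So the satisfied fraction of the clauses is $7/8+g/(8M')$.

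Choose $K\geq2/\eta$. For both problems, $b\leq n\leq Zb$ and $b^2\leq m\leq Zb^2$ with $Z=4(K+1)M$, once unused variables are discarded. Take $b=Z^{\lceil1/\epsilon\rceil}$. The reduction runs in polynomial time, and $b\geq n^{1-\epsilon}$ and $b\geq m^{1/2-\epsilon}$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}
\label{app:B}

\subsection{Preliminaries}

We assume that $n$ is large. As usual, we ignore the exponentially small errors in solving SDPs, diagonalizing matrices and sampling Gaussians. Three observations will be used repeatedly.
\begin{itemize}
\item Since $f$ is multilinear, a point of $[-1,1]^n$ can be moved to a vertex, one coordinate at a time, without decreasing $f$.
\item If a distribution on $[-1,1]^n$ has $\EE f\geq v$, then $\Pr(f\geq v/2)\geq v/(2\|f\|_1)$. When $v\geq\|f\|_1/\poly(n)$, polynomially many samples therefore give a point with $f\geq v/2$ with high probability.
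\item Let $w$ be a random vector whose coordinates have bounded sixth moments, so that $\EE f(w)^2\lesssim\|f\|_1^2$ by H\"older's inequality. Suppose that $w\notin[-1,1]^n$ with probability at most $n^{-20}$. By Cauchy--Schwarz, replacing $w$ by 0 on that event changes $\EE f(w)$ by $O(n^{-10}\|f\|_1)$. We call this \emph{clipping} $w$.
\end{itemize}

\subsection{The truncation}

\begin{theorem}[\cite{CW04}]
\label{thm:CW}
Let $B$ be a symmetric $N\times N$ matrix with zero diagonal. In randomized polynomial time one can find $z\in\{\pm1\}^N$ such that, with high probability,
$$
z^TBz\gtrsim\frac1{\log N}\max\{\ip{B,X}:X\succeq0,\ X_{ii}=1\text{ for all }i\}.
$$
\end{theorem}

Fix an optimal solution $(\lambda,\Lambda)$ of (\ref{eqn:dual}), with value $\tau$, and let $L=\Lambda-Q$. Then $L\succeq0$, $\lambda\geq0$ and $\Lambda_{ii}=L_{ii}\geq0$. Thus $Q\succeq-L$ and $\tr(L)\leq\tau$, which proves (\ref{eqn:cost}).

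\begin{lemma}
\label{lem:trunc}
We have $\|f_{(2)}\|_1\leq(n+1)\tau$. Moreover, one can efficiently find $x_0\in[-1,1]^n$ with $f(x_0)\gtrsim\tau/\log n$.
\end{lemma}

\begin{proof}
A positive semidefinite matrix $S$ has $|S_{ij}|\leq(S_{ii}+S_{jj})/2$. Summing this over the entries of the matrix in (\ref{eqn:dual}) gives the first claim.

Apply Theorem \ref{thm:CW} to $B=\left(\begin{smallmatrix}0&a^T/2\\a/2&Q\end{smallmatrix}\right)$. By SDP duality the maximum there equals $\tau$. After a global sign change $z=(1,x)$, and so $h:=f_{(2)}(x)\gtrsim\tau/\log n$.

If $x^TQx\geq h/2$, then one of $f(x)$ and $f(-x)$ is at least $h/2$. Otherwise $\alpha:=a^Tx\geq h/2$ and $x^TQx\geq-\alpha$. The odd part of $t\mapsto f(tx)$ is $\psi(t)=t\alpha+t^3\bA(x,x,x)$, and
$$
8\psi(1/12)-\psi(1/6)=\alpha/2.
$$
So $\psi(t)\geq\alpha/18$ for some $t\in\{\pm1/12,\pm1/6\}$. For this $t$ we get $f(tx)\geq\alpha/18-\alpha/36\geq h/72$.
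\end{proof}

\subsection{Splitting the cubic part}

Let $\bT=\sign(\bA)/n$, taken entrywise. Then
\begin{equation}
\label{eqn:split}
\|f\|_1=\|f_{(2)}\|_1+n\ip{\bA,\bT}.
\end{equation}
Let $G_{ii'}=\sum_{p,q}\bT_{ipq}\bT_{i'pq}$. This matrix is positive semidefinite with diagonal at most 1, so its eigenvalues lie in $[0,n]$. Let $\Pi_0=I$. For $j\geq1$, let $\Pi_j$ project onto the eigenspaces of $G$ with eigenvalue at least $2^j$. Put $\Delta_j=\Pi_j-\Pi_{j+1}$. We will use three facts.
\begin{itemize}
\item[(a)] $\Pi_j=0$ for $j>\log_2n$.
\item[(b)] $2^j\Pi_j$ has diagonal at most 1. For $j\geq1$ this holds because $2^j\Pi_j\preceq G$.
\item[(c)] $\Delta_jG\Delta_j\preceq G$ and $\Delta_jG\Delta_j\preceq2^{j+1}I$.
\end{itemize}
The identity on 3-tensors is the sum over $j\geq0$ of
$$
\Pi_j^{\otimes3}-\Pi_{j+1}^{\otimes3}=\Delta_j\otimes\Pi_j\otimes\Pi_j+\Pi_{j+1}\otimes\Delta_j\otimes\Pi_j+\Pi_{j+1}\otimes\Pi_{j+1}\otimes\Delta_j.
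$$
Since $\bA$ and $\bT$ are symmetric, we may move $\Delta_j$ to the last position. This gives
\begin{equation}
\label{eqn:scales}
\ip{\bA,\bT}=\sum_{0\leq j\leq\log_2n}\ip{\bA,\bT_j},\qquad\bT_j=(\Gamma_j\otimes\Delta_j)\bT,
\end{equation}
where $\Gamma_j=\Pi_j\otimes\Pi_j+\Pi_{j+1}\otimes\Pi_j+\Pi_{j+1}\otimes\Pi_{j+1}$. Note that $\|\Gamma_j\|\leq3$ and $(\Pi_j\otimes\Pi_j)\Gamma_j=\Gamma_j$.

\subsection{One distribution for each scale}

Fix $j$ and let $\gamma=2^j$. For independent standard Gaussian vectors $g,g'\in\RR^n$ and a large constant $C$, define
$$
x=\sqrt\gamma\,\Pi_jg,\qquad y=\sqrt\gamma\,\Pi_jg',\qquad z=\bT_j(g,g',\cdot),\qquad w_j=\frac{x+y}{C\sqrt{\log n}}+\frac{z}{C\log n}.
$$
We have $\EE\,xx^T=\EE\,yy^T=\gamma\Pi_j$ and $\EE\,zz^T\preceq9\Delta_jG\Delta_j$.

By (b), the coordinates of $x$ and $y$ are Gaussian with variance at most 1. By (c), each coordinate of $z$ has the form $g^TNg'$ with $\|N\|_F\leq3$. Its tails are exponential, since
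$$
\EE\exp(\pm g^TNg'/6)=\det(I-NN^T/36)^{-1/2}\leq(3/4)^{-1/2}.
$$
So for large $C$ the vector $w_j$ leaves $[-1,1]^n$ with probability at most $n^{-20}$, and it can be clipped.

Replacing $g$ by $-g$ changes the signs of $x$ and $z$. Replacing $g'$ by $-g'$ changes the signs of $y$ and $z$. Hence a monomial has mean zero unless its degrees in $x$, $y$ and $z$ have the same parity. In particular $\EE\,w_j=0$, and $x,y,z$ are uncorrelated, so $\|\EE\,w_jw_j^T\|\lesssim\gamma/\log n$ by (c). Among the cubic terms only those of degrees $(1,1,1)$ survive, and
$$
\EE\,\bA(x,y,z)=\gamma\ip{\bA,(\Pi_j\otimes\Pi_j\otimes I)\bT_j}=\gamma\ip{\bA,\bT_j}.
$$
Together with (\ref{eqn:cost}), this gives
\begin{equation}
\label{eqn:gain}
\EE f(w_j)\geq\frac{6\gamma\ip{\bA,\bT_j}}{C^3\log^2n}-O\Big(\frac{\gamma\tau}{\log n}\Big).
\end{equation}

\subsection{Conclusion}

The algorithm computes $x_0$, draws polynomially many samples of each clipped $w_j$, and moves the best of these points to a vertex. Let $v\geq0$ be the largest of $f(x_0)$ and the means of $f$ under the clipped $w_j$. By Lemma \ref{lem:trunc}, $\tau\lesssim v\log n$. Since $\gamma\geq1$, inequality (\ref{eqn:gain}) gives
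$$
\ip{\bA,\bT_j}\lesssim(v+n^{-10}\|f\|_1)\log^2n.
$$
By (\ref{eqn:split}), (\ref{eqn:scales}) and the first part of Lemma \ref{lem:trunc},
$$
\|f\|_1\lesssim(v+n^{-10}\|f\|_1)\,n\log^3n.
$$
Thus $v\gtrsim\|f\|_1/(n\log^3n)$, and with high probability the output has value at least $v/2$. \qed

\section{Proof of Theorem \ref{thm:C}}

We keep the notation of Appendix \ref{app:B}. If $\tau\geq1/(400\sqrt n)$, Lemma \ref{lem:trunc} suffices. Assume from now on that $\tau<1/(400\sqrt n)$.

Let $x_*$ be a satisfying assignment, so $f(x_*)=1/8$. In (\ref{eqn:clause}), the expression $\sum_iz_i-\sum_{i<j}z_iz_j$ equals 0, 2 or 0 when one, two or three literals are true. Hence $f_{(2)}(x_*)\geq0$. Let $\omega=x_*^TLx_*$. The semidefinite constraint in (\ref{eqn:dual}) gives $f_{(2)}(x_*)\leq\tau$ and $(a^Tx_*)^2\leq4\lambda\omega$. Therefore
$$
\omega=\tr(\Lambda)-x_*^TQx_*\leq\tau+a^Tx_*\leq\tau+2\sqrt{\tau\omega},
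$$
and so $\omega\leq(1+\sqrt2)^2\tau\leq6\tau$. Moreover $\bA(x_*,x_*,x_*)\geq1/8-\tau\geq1/16$. It follows that the vector $\bA(\cdot,x_*,x_*)$ has Euclidean norm at least $1/(16\sqrt n)$.

As in \cite{KN08}, we fix one argument of $\bA$ at random. For a uniform $r\in\{\pm1\}^n$, let $X_r$ solve
$$
\max\ \ip{\bA(r,\cdot,\cdot),X}\quad\text{subject to}\quad X\succeq0,\quad X_{ii}\leq1\text{ for all }i,\quad\ip{L,X}\leq6\tau.
$$
Both $0$ and $x_*x_*^T$ are feasible. By Khintchine's inequality $\EE|r^Tu|\geq\|u\|/\sqrt2$,
$$
\EE\ip{\bA(r,\cdot,\cdot),X_r}\geq\frac12\,\EE\,|\bA(r,x_*,x_*)|\geq\frac1{48\sqrt n}.
$$
Given $r$, sample $y\sim N(0,X_r)$ and let $w=r/2+y/(C\sqrt{\log n})$. For a large constant $C$, this vector can be clipped. In $\EE f(w)$ the terms of odd degree in $y$ vanish, and $\EE f(r/2)=0$. Since $\ip{Q,X_r}\geq-\ip{L,X_r}\geq-6\tau$, we get
$$
\EE f(w)=\frac{\EE\ip{Q,X_r}+\frac32\EE\ip{\bA(r,\cdot,\cdot),X_r}}{C^2\log n}\geq\frac{\frac1{32\sqrt n}-6\tau}{C^2\log n}\geq\frac{1}{64C^2\sqrt n\log n}.
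$$
As $\|f\|_1\leq1$, clipping and repeated sampling finish the proof. \qed

\section{Proof of Theorem \ref{thm:D}}
\label{app:D}

\subsection{From monomials to constraints}

\begin{lemma}
\label{lem:gadget}
Let $g$ be the sum of a list of $M'$ signed multilinear monomials whose degrees lie in $\cD(P)$. Using $k$ extra variables, one can build an instance of Max-CSP$(P)$ with $\Theta(M')$ constraints whose advantage is $c\,g/M'$, where $c$ lies between two positive constants depending only on $P$.
\end{lemma}

\begin{proof}
For each $j\in\cD(P)$, fix a set $S$ of size $j$ with $\widehat P(S)\neq0$. Given a monomial of degree $j$ and sign $\sigma$, form a $k$-tuple $z$ with the variables of the monomial in the positions of $S$ and extra variables elsewhere. Take the $2^{k-1}$ constraints $P(\xi_1z_1,\dots,\xi_kz_k)$, where $\xi\in\{\pm1\}^k$ satisfies $\prod_{i\in S}\xi_i=\sigma\,\sign\widehat P(S)$. In their sum all characters other than $\emptyset$ and $S$ cancel, which leaves
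$$
2^{k-1}\Big(\mu+|\widehat P(S)|\,\sigma\prod_{i\in S}z_i\Big).
$$
The numbers $2^k|\widehat P(S)|$ are positive integers. So repeating each group a bounded number of times makes the coefficient the same for all degrees.
\end{proof}

\subsection{Proof of part (i)}

Suppose first that $e=2$. Take the polynomial $g$ from the proof of Theorem \ref{thm:A} with $K=4$, and replace each $y_l$ by a product of $d-2$ new variables. The monomials now have degrees 2 and $d$, and the set of values of $g$ is unchanged. Thus $\max g/M'\geq1/5$ in case (Yes), and $\max g/M'\leq1/b$ in case (No). Lemma \ref{lem:gadget} gives an instance with $n\lesssim Mb$ and $m\lesssim Mb^2$. We finish by taking $b$ to be a large power of $M$.

Now let $e\geq4$. We use the hardness of approximating Max-Cut \cite{ALMSS98,Has01} in the following form. Let $(i,j)$ be a uniformly random oriented edge of a given graph with $M$ edges and no isolated vertices. There are rational constants $\theta$ and $\kappa>0$ such that it is NP-hard to distinguish
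$$
\text{(Yes)}\ \ \min_y\EE\,y_iy_j\leq-\theta-\kappa\qquad\text{from}\qquad\text{(No)}\ \ \min_y\EE\,y_iy_j\geq-\theta+\kappa,
$$
where $y$ ranges over $\pm1$ vectors.

\smallskip\noindent\emph{A form of degree $e$.} Take a real variable $u_i$ for each vertex and one more variable $u_0$. Let
\begin{align*}
h_4(u)&=\Big(2+\frac2\kappa\Big)\EE(u_i^2-u_0^2)^2+u_0^2\,\EE\,u_iu_j+\theta u_0^4,\\
h(u)&=(u_0^2+\EE\,u_i^2)^{e/2-2}\,h_4(u).
\end{align*}
Then $h$ is a nonzero form of degree $e$ with $\|h\|_1\lesssim1$. Its coefficients have a common denominator $Z\leq\poly(M)$. In case (Yes), $h(1,y)\leq-\kappa$ for some $\pm1$ vector $y$.

In case (No), let first $u_0=1$. Let $y_i\in\{\pm1\}$ be the sign of $u_i$, and let $\zeta=(\EE(u_i^2-1)^2)^{1/2}$. Since $|u_i-y_i|\leq|u_i^2-1|$, we have $\EE\,u_iu_j\geq\EE\,y_iy_j-2\zeta-\zeta^2$. So
$$
h_4(u)\geq\zeta^2+\frac2\kappa\zeta^2-2\zeta+\kappa\geq\zeta^2+\frac\kappa2.
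$$
By homogeneity and continuity, every real $u$ satisfies
$$
h_4(u)\geq\EE(u_i^2-u_0^2)^2+\frac\kappa2u_0^4\gtrsim(u_0^2+\EE\,u_i^2)^2.
$$
As $u_0^2+\EE\,u_i^2\geq\|u\|^2/(2M)$, we conclude that $h(u)\geq\|u\|^e/\poly(M)$.

\smallskip\noindent\emph{Passing to the hypercube.} Replace each $u_i$, including $u_0$, by a block of $b\geq2e$ Boolean variables with sum $s_i$. Let $p_{i,t}$ be the sum of the products over all ordered $t$-tuples of distinct variables in block $i$. On the hypercube, $p_{i,0}=1$, $p_{i,1}=s_i$ and
$$
p_{i,t+1}=s_i\,p_{i,t}-t(b-t+1)\,p_{i,t-1}.
$$
By induction, $p_{i,t}=s_i^t+\sum_{1\leq l\leq t/2}O(b^l)\,s_i^{t-2l}$ for $t\leq e$. Obtain $H$ from $h$ by replacing each monomial $\prod_iu_i^{t_i}$ with $\prod_ip_{i,t_i}$. Then $H$ is multilinear and homogeneous of degree $e$, and on the hypercube
\begin{equation}
\label{eqn:wick}
|H-h(s)|\lesssim\sum_{l=1}^{e/2}b^l\|s\|^{e-2l}.
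\end{equation}
The polynomial $g=-ZH$ is the sum of a list of $M'$ signed monomials with $b^e\lesssim M'\lesssim Zb^e$.

In case (Yes), make each block constant so that $s=b\cdot(1,y)$. By (\ref{eqn:wick}), $-H\geq\kappa b^e-\poly(M)\,b^{e-1}$. So $\max g/M'\gtrsim1$ once $b$ is a large power of $M$.

In case (No), the lower bound on $h$ and (\ref{eqn:wick}) show that $H\geq0$ whenever $\|s\|^2\geq\poly(M)\,b$, for a suitable polynomial. For all other $s$ we have $|H|\leq\poly(M)\,b^{e/2}$. So $\max g/M'\leq\poly(M)\,b^{-e/2}$.

Lemma \ref{lem:gadget} gives an instance with $n\lesssim Mb$ and $m\leq\poly(M)\,b^e$. None of the polynomials in $M$ depends on $\epsilon$. Taking $b=M^{C}$ with a large integer $C=C(\epsilon,P)$ proves part (i). \qed

\subsection{Proof of part (ii)}

We may assume $n\leq km$. If $d=1$ the problem is solved exactly by choosing signs. If $d=2$, Theorem \ref{thm:CW}, applied as in Lemma \ref{lem:trunc}, gives the ratio $O(\log m)$. In all remaining cases $\cD(P)$ consists of odd numbers, so $f(-x)=-f(x)$.

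We first show that for any odd multilinear $\varphi$ of degree at most $d$, one can sample a point of $[-1,1]^n$ with
\begin{equation}
\label{eqn:infl}
\EE\,\varphi\gtrsim\sum_i\|\partial_i\varphi\|_2.
\end{equation}
Let $\xi=(r+r')/2$ for independent uniform $r,r'\in\{\pm1\}^n$. Put $w_i=\sign\,\partial_i\varphi(\xi)$ if $\xi_i=0$, and $w_i=0$ otherwise. The polynomial $t\mapsto\varphi(\xi+tw)$ has degree at most $d$, and its derivative at 0 is $Y=\sum_{i:\xi_i=0}|\partial_i\varphi(\xi)|$. By interpolation, $|\varphi(\xi+tw)|\gtrsim Y$ for some $t\in\{0,1/d,\dots,1\}$. Since $\varphi$ is odd, we can make this value positive by negating the point if necessary.

Now $\partial_i\varphi(\xi)$ does not depend on $\xi_i$. It is a polynomial of degree less than $d$ in $(r,r')$, with $L^2$ norm at least $2^{-d/2}\|\partial_i\varphi\|_2$. The $L^1$ and $L^2$ norms of such a polynomial are equivalent up to a constant depending on $d$ \cite[Chapter 9]{OD14}. Hence $\EE\,Y\gtrsim\sum_i\|\partial_i\varphi\|_2$, which proves (\ref{eqn:infl}).

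Let $f$ have $M\lesssim m$ monomials. Let $U$ be the set of variables that occur in more than $D=M^{1-1/d}$ of them, so that $|U|\leq dM^{1/d}$. Let $f_U$ be obtained from $f$ by setting the other variables to 0. Each variable occurs in $O(|U|^{d-1})=O(D)$ monomials of $f_U$. By Cauchy--Schwarz,
$$
\|f\|_1\leq\sum_{i\notin U}\|\partial_if\|_1+\sum_{i\in U}\|\partial_if_U\|_1\lesssim\sqrt D\,\Big(\sum_i\|\partial_if\|_2+\sum_i\|\partial_if_U\|_2\Big).
$$
Apply (\ref{eqn:infl}) to $f$ and to $f_U$, and keep the better result. By the observations in Appendix \ref{app:B}, we find $x\in\{\pm1\}^n$ with $f(x)\gtrsim\|f\|_1/m^{1/2-1/(2d)}$ with high probability. \qed

\end{document}
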